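# The closure of the set of nonlinear elasticity functionals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which finite-strain elastic energies can be obtained by mixing a stiff and a soft isotropic material. In every dimension $n\ge2$, the $\Gamma$-limits of two-phase hyperelastic composites are exactly the nonnegative, lower semicontinuous, frame-indifferent functionals that vanish at the identity. This holds with or without orientation preservation and non-interpenetration. Under standard growth, the closure of the homogenized densities of periodic two-phase composites is exactly the set of nonnegative, frame-indifferent, quasiconvex functions that vanish at the identity. These are the finite-strain counterparts of the theorems of Camar-Eddine–Seppecher and Milton–Cherkaev.

## 1. Introduction

### Previous results

Which elastic behaviours can a composite have, if its phases may be arbitrarily stiff and soft? In linear elasticity there are two classical answers.

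* Milton and Cherkaev [19] showed that every positive definite elasticity tensor is realizable with two isotropic phases.
* Camar-Eddine and Seppecher [9] proved that, in dimension three, the Mosco closure of the isotropic elasticity functionals consists of all nonnegative, lower semicontinuous, objective quadratic functionals.

Bogdan [5] recently characterized the linear tensor closures for a fixed solid mixed with void or with a rigid phase.

At finite strain, to my knowledge, only partial results are known.

* Milton [16] approximated every curve of Cauchy–Green tensors by the motion of a periodic mechanism of ideal bars and pivots. In [17, §5] he asked which multimode and non-affine deformations are possible.
* The Kempe-type universality theorems [14, 1] describe the kinematics of ideal linkages, but not the energy of an elastic body.
* Düll, Engl and Kreisbeck [12] found the $\Gamma$-limit of a high-contrast checkerboard under non-interpenetration. Li and Kohn [15] treated the rotating-squares and kagome lattices.
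* Homogenization can destroy polyconvexity [7, 4]. For nonconvex $G$-closures there is a weak locality result [3].
* Milton's question about correlations between finite compression and shear [18, Problem 12] is studied for particular phases and loadings in [5].

We give the finite-strain versions of both linear theorems.

### Results

Fix $n\ge2$ and $1<p<\infty$. Write $GL^+=\{F:\det F>0\}$. A *rigid motion* is a map $x\mapsto Rx+b$ with $R\in SO(n)$. Fix a lower semicontinuous $W_0:\mathbb R^{n\times n}\to[0,\infty]$ such that:

* **(H1)** $W_0(RFQ)=W_0(F)$ for all $R,Q\in SO(n)$;
* **(H2)** $W_0(I)=0$, $W_0$ is differentiable at $I$, and $W_0\ge c\operatorname{dist}^p(\cdot,SO(n))$ for some $c>0$;
* **(H3)** $W_0$ is bounded on compact subsets of $GL^+$.

One example is $\operatorname{dist}^p(F,SO(n))$. Another, with $p=2$, is the neo-Hookean energy $|F|^2-n-2\log\det F$, set to $+\infty$ off $GL^+$.

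A *two-phase coefficient* is a measurable function $a$ taking two values $0<\delta<K<\infty$. Let $\Omega$ be a bounded Lipschitz domain. Let $\mathcal A\subset W^{1,p}(\Omega;\mathbb R^n)$ be any class that is invariant under rigid motions and contains the restrictions of all orientation-preserving bi-Lipschitz homeomorphisms of $\mathbb R^n$. Thus $\mathcal A$ may be all of $W^{1,p}$, or it may impose $\det\nabla u>0$ and the Ciarlet–Nečas condition. On $L^p=L^p(\Omega;\mathbb R^n)$ define
$$E_a(u)=\int_\Omega a(x)W_0(\nabla u)\,dx\quad\text{if }u\in\mathcal A,\qquad E_a(u)=+\infty\quad\text{otherwise.}$$

**Theorem 1.** *A functional $\mathcal F:L^p\to[0,\infty]$ is the $\Gamma(L^p)$-limit of $E_{a_k}$, for some sequence of two-phase coefficients $a_k$, if and only if*

1. *$\mathcal F$ is lower semicontinuous;*
2. *$\mathcal F(g\circ u)=\mathcal F(u)$ for every rigid motion $g$;*
3. *$\mathcal F(\mathrm{id})=0$.*

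*If $\mathcal F$ is also weakly lower semicontinuous, the convergence can be taken in the sense of Mosco.*

In particular, every closed subset of $L^p$ that contains the identity and is invariant under rigid motions is the exact set of macroscopic deformations of some limit material. This answers a variational form of the question in [17]. Nonlocal, strain-gradient and fracture energies are also limits of elastic two-phase composites, whenever they satisfy 1–3.

From now on, *periodic* means $\mathbb Z^n$-periodic. For periodic $a$, consider the cell formula
$$W_a(F)=\inf_{k\in\mathbb N}\ \inf\Big\{k^{-n}\int_{(0,k)^n}a\,W_0(F+\nabla\varphi)\,dx:\ \varphi\in W^{1,p}_{\rm loc}\text{ is }k\mathbb Z^n\text{-periodic}\Big\}.$$
If $W_0$ is continuous and $W_0\le C(1+|F|^p)$, this is the homogenized density of Braides and Müller [6, 20], and it is quasiconvex. Let $\mathcal Q$ be the set of quasiconvex $W:\mathbb R^{n\times n}\to[0,\infty)$ with $W(I)=0$ and $W(RF)=W(F)$ for all $R\in SO(n)$.

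**Theorem 2.**

(a) *Suppose $W_0$ is continuous and $W_0\le C(1+|F|^p)$. Then the closure of $\{W_a: a\text{ periodic and two-phase}\}$ under locally uniform convergence is exactly $\mathcal Q$.*

(b) *For any $W_0$ satisfying (H1)–(H3), every $W\in\mathcal Q$ is a locally uniform limit on $GL^+$ of such densities $W_a$. So is every frame-indifferent polyconvex $W$ with values in $[0,\infty]$ that vanishes at $I$ and is finite and continuous on $GL^+$. This remains true if $Fx+\varphi$ is required to be an orientation-preserving homeomorphism.*

Here *polyconvex* means a convex lower semicontinuous function of the minors.

Both theorems concern energies and global minimization. Our composites have many states separated by high barriers, and we do not claim that low-energy paths join these states. The contrast is unbounded, and volume fractions are not prescribed. We do not assert convergence of tangent moduli.

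### Method

The key idea is the asymptotic rigidity argument of [12]. Apply geometric rigidity to each stiff piece and match the resulting rigid motions at the hinges. Elementary geometry then leaves few possibilities for a small cluster of pieces, and overlapping clusters must all make the same choice. In [12] this argument is used to analyse the checkerboard. We use it to design a structure whose possible choices form an arbitrary prescribed finite list.

Section 3 constructs a thin bar with several prescribed lengths. Section 4 assembles such bars into overlapping clusters, each of which must select one state from the list. Section 5 turns this linkage into a composite and assigns an energy to each state.

We also borrow the braced parallelogram from linkage theory [14], and algebraically independent coordinates from generic rigidity theory [10].

## 2. Preliminaries

**Linkages.** A *body* is the closure of a bounded Lipschitz domain. A *linkage* is a locally finite family of bodies, any two of which share at most one point. Shared points are *joints*. A *realization* assigns a rigid motion to each body, so that all bodies containing a joint send it to the same place. Bodies may overlap in a realization.

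A *string* is a segment whose ends lie on bodies. It does not constrain realizations. Its *stretch* is the distance between the images of its ends, divided by its length.

The *spindle* of radius $r$ about a segment is the convex hull of the segment and the orthogonal $(n-1)$-disc of radius $r$ centred at its midpoint.

**Extending motions.** An *$L$-motion* of $X\subset\mathbb R^n$ is a family $\phi^s:X\to\mathbb R^n$, of class $C^1$ in $s\in[0,1]$, with $\phi^0=\mathrm{id}$ and
$$|\phi^s(x)-\phi^s(y)|\ge |x-y|/L,\qquad |\partial_s\phi^s(x)-\partial_s\phi^s(y)|\le L|x-y|. \tag{1}$$
An *elementary map* is a map $\mathrm{id}+\psi$ on $\mathbb R^n$ with $\operatorname{Lip}\psi\le\frac12$. It is an orientation-preserving bi-Lipschitz homeomorphism. We call it periodic if $\psi$ is periodic.

**Lemma 3.** *The endpoint $\phi^1$ of an $L$-motion extends to a composition of at most $N(n,L)$ elementary maps. Each factor fixes the points fixed by all $\phi^s$. If $X$ and $\phi^s-\mathrm{id}$ are periodic, so are the factors.*

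*Proof.* Take $N\ge2\sqrt n L^2$ and $s_i=i/N$. On $\phi^{s_i}(X)$, the map $\phi^{s_{i+1}}\circ(\phi^{s_i})^{-1}-\mathrm{id}$ is $L^2/N$-Lipschitz. Extend each component $\psi$ by McShane's formula $x\mapsto\inf_y(\psi(y)+L^2N^{-1}|x-y|)$. This formula preserves periodicity. ∎

In our applications $X$ is a union of pieces. On each piece $\phi^s$ is affine, and $\nabla\phi^s$, its inverse and $\partial_s\nabla\phi^s$ are bounded. So (1) holds within each piece.

Two pieces with a common point $z$ are *transversal* if
$$|\phi^s(x)-\phi^s(y)|\ge c\big(|\phi^s(x)-\phi^s(z)|+|\phi^s(y)-\phi^s(z)|\big) \tag{2}$$
for all $s$, all $x$ in one piece and all $y$ in the other. Then (1) holds for these $x,y$ too. To see this, compare both points with $z$, using (2) at time $s$ for the first inequality and at time $0$ for the second.

**Lemma 4 (a tension test).** *There are $\lambda>1$, $\tau>0$ and an upper triangular matrix $F_*$ with positive diagonal such that $F_*e_1=\lambda e_1$, $W_*:=W_0(F_*)\in(0,\infty)$, and*
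$$W_0(F)\ge W_*+\tau(|F\nu|-\lambda)\qquad\text{for all }F\text{ and all unit vectors }\nu. \tag{3}$$

*Proof.* The function $W_0(F)-\tau|Fe_1|$ is coercive and lower semicontinuous. Let $F_*$ minimize it, and put $\lambda=|F_*e_1|$. Since $DW_0(I)=0$, the minimum is less than $-\tau$. Thus $W_*<\tau(\lambda-1)$, so $\lambda>1$ and $W_*>0$.

With $d=\operatorname{dist}(F_*,SO(n))\ge\lambda-1$ we get $cd^p<\tau d$. Hence $\det F_*>0$ for small $\tau$. Left multiplication by a rotation makes $F_*$ upper triangular with positive diagonal. Minimality gives (3) for $\nu=e_1$, and isotropy gives it for all $\nu$. ∎

## 3. A bar with prescribed lengths

Fix $m\ge1$, $L\ge1$ and $0<\alpha\le1$. Let $D(\ell)$ be the spindle of radius $\alpha$ about $[0,\ell e_1]$.

**Proposition 5.** *Let $\ell_0,\dots,\ell_m\in[1/L,L]$ be distinct, and let $\Lambda\subset\mathbb R$ be countable. Put $A_\ell=\operatorname{diag}(\ell/\ell_0,1,\dots,1)$. There is a finite connected linkage in $D(\ell_0)$, with strings $\sigma_1,\dots,\sigma_m$, that meets $\partial D(\ell_0)$ exactly at the two tips and has the following properties.*

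(i) *In realizations, the distance between the tips takes finitely many values. The values other than $\ell_0,\dots,\ell_m$, called spurious, lie outside $\Lambda$. If the distance is $\ell_j$ with $j\ge1$, then $\sigma_j$ has stretch $\lambda$.*

(ii) *For each $j$ there is a composition $\Psi_j$ of at most $C$ elementary maps, each equal to the identity outside $D(\ell_0)$, such that $A_{\ell_j}\Psi_j$ is a rigid motion on every body. On a spindle about $\sigma_i$, this map is affine, with gradient $F_*$ if $i=j$ and $I$ otherwise.*

(iii) *The two bodies containing the tips have volume at least $1/C$.*

*The constant $C$ depends only on $n,W_0,m,L,\alpha$.*

*Proof.* The bar is a pencil-shaped solid cut into nested conical plates. Each gap between consecutive plates will have exactly two possible widths.

**Parameters.** Put
$$b=\frac1{2L},\qquad\kappa=\frac\alpha L,\qquad\eta=\frac{\kappa b}4,\qquad\theta=\frac b{16(m+1)}.$$
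For a large integer $N$, index the gaps by pairs $k=(j,i)$ with $0\le j\le m$ and $1\le i\le N$, arranged in any order. Choose parameters
$$\beta\in(b,3b/2),\qquad d_k\in\Big(\frac b{4N},\frac{2L}N\Big),\qquad \beta+\sum_{i=1}^Nd_{(j,i)}=\ell_j\quad(0\le j\le m). \tag{4}$$
They range over a relatively open subset of an affine space. This set is nonempty, as $d_{(j,i)}=(\ell_j-\beta)/N$ shows.

Define the closed widths by $w_{(j,1)}=d_{(j,1)}/(\lambda-1)$ and $w_{(j,i)}=\theta/N$ for $i\ge2$. Put $\mu_k=w_k+d_k/2$. Fix $N$, depending only on $m,L,\alpha,\lambda$, so large that
$$\sum_k(w_k+\theta/N)\le b/4,\qquad \mu_k\le\eta/8.$$

**Plates.** Write $x=(x_1,x')$ and $\xi(x)=x_1-|x'|$. Given *openings* $o_k\in[0,d_k]$, set $\ell=\beta+\sum_k o_k$ and
$$\Pi(\ell)=\{x:\ |x'|\le\kappa\min(x_1,\ \ell-x_1,\ b/4)\}.$$
Remove from $\Pi(\ell)$ the gaps $\{\xi_k<\xi<\xi_k+w_k+o_k\}$. The first gap starts at $\xi=b/4$, and each later gap starts $\theta/N$ after the preceding one ends.

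All gaps lie in $\{b/4\le\xi\le\ell-b/2\}$, and hence in the cylindrical part of $\Pi(\ell)$. The remaining components are bodies, which we call *plates*. Changing the openings only translates the plates along $e_1$.

**Rungs and strings.** Let $\mathcal N=\{e_1\pm e_i:2\le i\le n\}$. For every gap $k$, every $\nu\in\mathcal N$ and every $\rho\in\{\eta/4,\eta/2,3\eta/4\}$, draw the *rung* from
$$\xi_ke_1+\rho\nu\qquad\text{to}\qquad(\xi_k+w_k+o_k)e_1+(\rho-\mu_k)\nu .$$
It crosses the gap from one plate to the next. Its squared length is $(o_k-d_k/2)^2+\mu_k^2$. This is the same when the gap is *closed* ($o_k=0$) as when it is *open* ($o_k=d_k$).

In *state $j$*, the gaps $(j,i)$ are open and all others are closed, so $\ell=\ell_j$. The linkage consists of the plates in state $0$ and spindles of a small radius $r_0$ about the rungs. For $j\ge1$, the string $\sigma_j$ is the part of the axis that crosses gap $(j,1)$. Property (iii) is clear.

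**Proof of (i).** Consider two consecutive plates in a realization. Normalize so that the left plate is unrotated and its apex $\xi_ke_1$ is placed at $0$. Suppose the right plate has rotation $R$ and its facing apex is placed at $q$. The rung vectors are then
$$(q-\mu_kR\nu)+\rho(R\nu-\nu).$$
For fixed $\nu$ they have equal length for three values of $\rho$, so $R\nu=\nu$. Since $\mathcal N$ spans $\mathbb R^n$, we get $R=I$.

Now $|q-\mu_k\nu|^2=d_k^2/4+\mu_k^2$ for all $\nu\in\mathcal N$. This forces $q'=0$ and $q_1\in\{w_k,w_k+d_k\}$. So every gap is closed or open. The distance between the tips is $\beta+\sum_{k\in O}d_k$, where $O$ is the set of open gaps.

Suppose this linear function is constant on the parameter set (4). Then it equals $\sum_jt_j(\beta+\sum_id_{(j,i)})$ for some real numbers $t_j$. Comparing coefficients gives $t_j\in\{0,1\}$ and $\sum_jt_j=1$. Thus $O$ is the set of open gaps of one state.

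For every other $O$ the function is nonconstant. So for almost every choice of parameters its value avoids $\Lambda\cup\{\ell_0,\dots,\ell_m\}$. Fix such a choice. Since $w_{(j,1)}+d_{(j,1)}=\lambda w_{(j,1)}$, (i) follows.

**Proof of (ii).** Interpolate the openings linearly from state $0$ to state $j$. The length $\ell(s)$ stays in $[1/L,L]$. Define $\phi^s$ as follows.

* The plates translate.
* Each rung spindle follows its rung by an axial stretch, a rotation in $\operatorname{span}(e_1,\nu)$ and a translation. At $s=1$ the axial stretch is $1$.
* The spindle of radius $r_0$ about $\sigma_j$ follows its gap with gradient $(1-s)I+sF_*$. This matrix is triangular with positive diagonal. The other string spindles translate.

For small $r_0$, these pieces are uniformly transversal or uniformly separated. Indeed, $\xi$ is $\sqrt2$-Lipschitz, and it increases along every rung and string at a rate bounded below. So a point $y$ of a moved spindle lies in the closure of its gap, and $|\xi(y)-\xi(z)|\ge c|y-z|$ at each end $z$. The plate at $z$ lies on the other side of the level set of $\xi$ through $z$. This gives (2).

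Within one gap, the $x'$-projections of the rungs and the string are at least $\eta/8$ apart. All other disjoint pieces have separated ranges of $\xi$.

Finally, every cross-section of $\Pi(\ell)$ has at most half the radius of the corresponding cross-section of $D(\ell)$. So the end plates are transversal to the closed exterior of $D(\ell)$, and the other pieces stay away from it.

All velocities are bounded. Hence $A_{\ell(s)}^{-1}\phi^s$, extended by the identity outside $D(\ell_0)$, satisfies (1) with a constant depending only on $n,W_0,m,L,\alpha$. Lemma 3 gives $\Psi_j$. ∎

## 4. A linkage with prescribed states

By an *isotopy* we mean a smooth family $f^s$, $0\le s\le1$, of diffeomorphisms of $\mathbb R^n$ such that:

* $f^0=\mathrm{id}$, and all $f^s$ equal the identity on a fixed ball about $0$;
* $f^s(x)-F^sx$ is periodic, for a smooth path $F^s$ in $GL^+$.

**Proposition 6.** *Let $f_0^s=\mathrm{id},f_1^s,\dots,f_m^s$ be isotopies. Write $f_j=f_j^1$, and assume that the matrices $F_j=F_j^1$ are rational. There is a constant $C$ such that, for all small $h$ with $1/h\in\mathbb N$, there exist*

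* *a periodic linkage, with strings $\sigma_1,\dots,\sigma_m\subset B(0,2h)$ and their integer translates;*
* *joints $x_v$, $v\in h\mathbb Z^n$, with $|x_v-v|\le h^2$ and $x_{v+z}=x_v+z$ for $z\in\mathbb Z^n$;*
* *maps $\Phi_0,\dots,\Phi_m:\mathbb R^n\to\mathbb R^n$,*

*with the following properties.*

(i) *$F_j^{-1}\Phi_j$ is a composition of at most $C$ periodic elementary maps, and $|\Phi_j-f_j|\le Ch$.*

(ii) *$\Phi_j$ is a rigid motion on each body. On a spindle about $\sigma_i$, the value of $W_0(\nabla\Phi_j)$ is $W_*$ if $i=j$ and $0$ otherwise.*

(iii) *Let $U\ni0$ be bounded, open and connected. There is a finite connected sublinkage $\mathcal L_U$, within distance $4nh$ of $U$, that contains the ends of $\sigma_1,\dots,\sigma_m$. For each $v\in h\mathbb Z^n\cap U$ it contains a body $B_v\ni x_v$ with $\operatorname{diam}B_v\le Ch$ and $|B_v|\ge h^n/C$.*

(iv) *For every realization of $\mathcal L_U$ there are an index $j$ and a rigid motion $g$ such that each $x_v$, $v\in h\mathbb Z^n\cap U$, is placed at $g(\Phi_j(x_v))$. If $j\ge1$, then $\sigma_j$ has stretch $\lambda$.*

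*Proof.* All constants are independent of $h$.

**Step 1: the graph.** Take the Kuhn triangulation of $\mathbb R^n$ with vertices $h\mathbb Z^n$, in which each cube is divided into $n!$ simplices. Join the barycentre of each $n$-simplex to its vertices. The resulting graph is the $1$-skeleton of a refined triangulation, so its edges do not cross, even for $n=2$.

Each original simplex now carries a complete graph on $n+2$ nodes, which we call a *cluster*. A *ridge* is an $(n-2)$-face of the original triangulation. For small $h$, the nodes of a cluster are distinct modulo $\mathbb Z^n$. So are the vertices of the simplices around a ridge.

**Step 2: generic positions.** For all nodes $v$ and all $j$, choose points $P_j(v)$ with
$$|P_j(v)-f_j(v)|\le h^2,\qquad P_j(v+z)=P_j(v)+F_jz\quad(z\in\mathbb Z^n),$$
subject to two conditions.

* **(G1)** The coordinates of the points $P_j(v)$, for $0\le j\le m$ and $v\in[0,1)^n$, are algebraically independent over $\mathbb Q$.
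* **(G2)** Let $v_1,\dots,v_k$ be the vertices surrounding a ridge, in cyclic order. In the configuration $P_j$, let $\omega_i$ be the oriented angle about the ridge from $v_i$ to $v_{i+1}$. Then no sum of the $\omega_i$ over a nonempty proper set of indices lies in $\pi\mathbb Z$.

Almost every choice satisfies (G1). A sum in (G2) contains exactly one of $\omega_{i-1},\omega_i$ for some $i$. Turning $P_j(v_i)$ about the ridge then changes the sum at unit rate. So almost every choice also satisfies (G2).

Put $x_v=P_0(v)$. For an edge $e=vv'$, put $\ell_j(e)=|P_j(v)-P_j(v')|$. By (G1), the numbers $\ell_0(e),\dots,\ell_m(e)$ are positive and distinct.

**Step 3: an anchor.** The anchor will exclude a global reflection. Fix a simplex $\Delta$ of the refined triangulation that has $0$ as a vertex. All $f_j^s$ are the identity on $\Delta$.

Let the *anchor* be the solid copy of $\Delta$ shrunk about its barycentre by a factor close to $1$. Denote corresponding vertices of $\Delta$ and the anchor by $v_i$ and $v_i^*$. Choose the factor, depending only on $n$, so that any points $y_i$ with
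$$|y_i-v_i^*|\le2|v_i-v_i^*| \tag{5}$$
span a simplex with the same orientation as $\Delta$.

Join $v_i^*$ to $v_i$ by a slightly bent chain of two equal segments, called *legs*, of total length less than $2|v_i-v_i^*|$. Apart from its ends, this chain lies in the interior of $\Delta$ and outside the anchor. The whole figure has a fixed shape, scaled by $h$.

Since the chain is bent, its free end can be moved smoothly to any point within $h^2$ of $v_i$, without changing the lengths of the legs. Attach it to $P_0(v_i)$. Repeat this construction periodically.

**Step 4: moving the graph.** Fix $j$, and move the nodes along
$$P^s(v)=f_j^s(v)+(1-s)(P_0(v)-v)+s(P_j(v)-f_j(v)).$$
Keep the edges straight. Translate the anchor at $z\in\mathbb Z^n$ by $F_j^sz-z$, and let its legs follow the nodes.

The maps $f_j^s$ are uniformly bi-Lipschitz and have bounded second derivatives. Hence on any ball of radius $O(h)$, $P^s$ is within $O(h^2)$ of an affine map with gradient in a fixed compact subset of $GL^+$. Each moved edge is also within $O(h^2)$ of the $f_j^s$-image of the original edge. Therefore:

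* edge lengths lie in $[h/L,Lh]$ for a fixed $L$;
* edges with a common node make an angle of at least $c$;
* other edges are at least $ch$ apart.

The corresponding angle and distance bounds hold for the legs and anchors. So for a small fixed $\alpha$, the anchors and the spindles of radius $\alpha h$ about the edges and legs are pairwise transversal or at least $ch$ apart, at all times.

Let $X$ be the union of these pieces at time $0$. Move each spindle by an axial stretch followed by a rigid motion. If $\nu(s)$ is the direction of its axis, choose the rotation by solving
$$\dot R=(\dot\nu\otimes\nu-\nu\otimes\dot\nu)R,\qquad R(0)=I.$$
Here $|\dot\nu|\le C$. This defines $\phi^s$ on $X$, and
$$|\phi^s-f_j^s|+|\partial_s\phi^s-\partial_sf_j^s|\le Ch.$$
For $x,y$ in disjoint pieces we have $|x-y|\ge ch$, and
$$|\phi^s(x)-\phi^s(y)|\ge\max(ch,\ c|x-y|-Ch),\qquad|\partial_s\phi^s(x)-\partial_s\phi^s(y)|\le C|x-y|+Ch.$$
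Thus (1) holds uniformly in $h$. It also holds for $(F_j^s)^{-1}\phi^s$, whose displacement is periodic. By Lemma 3, $\phi^1$ extends to $F_j\Theta_j$, where $\Theta_j$ is a composition of at most $C$ periodic elementary maps.

**Step 5: the linkage.** Enumerate the edges modulo $\mathbb Z^n$. In the spindle of each edge $e$ in turn, place a bar from Proposition 5, scaled by $h$, with lengths $\ell_0(e),\dots,\ell_m(e)$. Copy it periodically.

For $\Lambda$, take all real numbers that are algebraic over the field generated by the coordinates in (G1) and the spurious lengths of the earlier bars. This set is countable and invariant under scaling by the rational number $h$.

The linkage consists of these bars, the anchors and the leg spindles. Keep the strings only in the bar of the edge $[0,he_1]$ and its translates.

The maps of Proposition 5(ii) act in spindles with disjoint interiors. Their factors therefore glue to at most $C$ periodic elementary maps, with composition $\Psi_j$. Put $\Phi_j=F_j\Theta_j\Psi_j$.

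On each edge spindle, $F_j\Theta_j$ is the axial stretch to length $\ell_j(e)$ followed by a rigid motion. This proves (ii). Also $\Phi_j(x_v)=P_j(v)$, and $\Phi_j$ is uniformly Lipschitz. This proves (i).

Let $\mathcal T_0$ be the set of original simplices meeting $U$. Let $\mathcal T_1$ consist of the simplices containing a ridge of a member of $\mathcal T_0$. Since $U$ is open and connected, both families are connected through common facets. Let $\mathcal L_U$ consist of the bars in the clusters of $\mathcal T_1$, together with the anchor at $0$ and its legs. Then (iii) follows from Proposition 5(iii).

**Step 6: each cluster selects one state.** Fix a realization of $\mathcal L_U$ and a cluster. The distances between $n+2$ points in $\mathbb R^n$ satisfy a nontrivial rational polynomial equation, namely the vanishing of the Cayley–Menger determinant.

Let $\mathcal E_j$ be the set of edges $e$ of the cluster whose realized length is $\ell_j(e)$. Suppose that no $\mathcal E_j$ contains all the edges. We claim that the realized lengths are then algebraically independent, which is a contradiction.

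Consider a rational polynomial relation among the numbers $\ell_j(e)^2$, where $e\in\mathcal E_j$ and $0\le j\le m$. By (G1) and the rationality of the $F_j$, it holds for all positions of the $n+2$ nodes in the $m+1$ states. A cluster with one edge deleted consists of two $n$-simplices joined along a facet, so its edge lengths can be varied independently. The polynomial therefore vanishes on an open set, and so it is zero.

Thus the nonspurious lengths are algebraically independent. Now adjoin the spurious lengths in the order of Step 5. Each is transcendental over all the preceding numbers. This proves the claim.

So all edges of a cluster have the lengths of a single state $j$. Neighbouring clusters share an edge, so $j$ is the same throughout $\mathcal T_1$. Proposition 5(i) gives the assertion about $\sigma_j$.

**Step 7: no folds or reflections.** Each cluster $T$ is now placed by an isometry $g_T$ applied to its configuration $P_j$. Let $\epsilon_T=\pm1$ be the determinant of this isometry.

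Around a ridge of a simplex in $\mathcal T_0$, the angles close up both in $P_j$ and in the realization:
$$\sum_i\omega_i\equiv\sum_i\epsilon_{T_i}\omega_i\equiv0\pmod{2\pi}.$$
So the sum of the $\omega_i$ with $\epsilon_{T_i}=-1$ lies in $\pi\mathbb Z$. By (G2), all these signs agree.

Two isometries with the same sign that agree on a facet are equal. Hence $g_T$ is a single isometry $g$ throughout $\mathcal T_0$. The legs force (5) in the frame of the anchor, so $g$ preserves orientation. This proves (iv). ∎

**Remark 7.** Suppose only that each $f_j$ is smooth, equals the identity near $0$, and differs from $F_jx$ by a periodic map. Here $F_j$ is any rational matrix, and still $f_0=\mathrm{id}$. For fixed small $h$, properties (ii)–(iv) remain true, with $C$ depending on $h$ and with $\Phi_j-F_jx$ periodic and Lipschitz.

Indeed, only Step 4 used the isotopies. Instead, choose $L$ to bound the finitely many ratios $\ell_j(e)/h$ and their inverses. Define $\phi^1$ directly by axial stretches and rigid motions, keeping $\phi^1-F_jx$ periodic. It is Lipschitz because the reference pieces are transversal or separated. Extend $\phi^1-F_jx$ by McShane's formula, and use the resulting extension of $\phi^1$ in place of $F_j\Theta_j$.

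## 5. From the linkage to an elastic composite

We use the geometric rigidity theorem ([13, Theorem 3.1] for $p=2$; see [11, §2.4] for $1<p<\infty$). For a bounded Lipschitz domain $B$ and $u\in W^{1,p}(B;\mathbb R^n)$, there is $R\in SO(n)$ with
$$\|\nabla u-R\|_{L^p(B)}\le C(B,p)\,\|\operatorname{dist}(\nabla u,SO(n))\|_{L^p(B)}. \tag{6}$$

Fix a linkage from Proposition 6, or from Remark 7 if $W_0$ has $p$-growth. Fix $c_0=0$, numbers $c_1,\dots,c_m\ge0$, and $\delta>0$. Call the joints and the string ends *marked points*.

For small $t>0$, let $Z_j$ be the cylinder with axis $\sigma_j$ and radius $r_jt$, where $r_j$ is determined by
$$|Z_j|=t^{n-1}c_j/W_*.$$
If $c_j=0$, including the case $j=0$, let $Z_j$ be empty and $r_j=0$. Put $r=1+\max_jr_j$.

Let $S_t$ be the union of all bodies, all integer translates of the $Z_j$, and the balls $B(z,rt)$ about the marked points. Define the periodic two-phase coefficient
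$$a_t=t^{1-n}\ \text{ on }S_t,\qquad a_t=\delta\ \text{ elsewhere.}$$

In one period cell, the balls have total volume $O(t^n)$. So do the parts of the cylinders outside the string spindles. Since $W_0(\nabla\Phi_j)$ is bounded, Proposition 6(ii) gives
$$\int_{(0,1)^n}a_tW_0(\nabla\Phi_j)\le c_j+\delta\|W_0(\nabla\Phi_j)\|_\infty+O(t). \tag{7}$$

For the lower bound, let $U$ be as in Proposition 6. Let $V$ be an open set containing $\mathcal L_U$ and $\sigma_1,\dots,\sigma_m$. For $u\in W^{1,p}(V;\mathbb R^n)$, put $E=\int_Va_tW_0(\nabla u)$. Let $y(z)$ be the mean of $u$ over $B(z,rt)$.

**Lemma 8 (asymptotic rigidity).**

(a) *For small $t$ and all $v,v'\in h\mathbb Z^n\cap U$, we have $|y(x_v)-y(x_{v'})|\le C(1+E)^{1/p}$, with $C$ independent of $t$ and $u$.*

(b) *Given $M,\varepsilon>0$, the following holds for all sufficiently small $t$. If $E\le M$, there are an index $j$ and a rigid motion $g$ such that, for all $v\in h\mathbb Z^n\cap U$,*
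$$|y(x_v)-g(\Phi_j(x_v))|\le\varepsilon,\qquad \frac1{|B_v|}\int_{B_v}|u-y(x_v)|\le\operatorname{diam}B_v+\varepsilon,$$
*and*
$$\int_{Z_j}a_tW_0(\nabla u)\ge c_j-\varepsilon.$$

*Proof.* Constants may depend on the linkage, but not on $t$ or $u$. Since $p>1$, there is a finite $q>np/(n-1)$ with $W^{1,p}\subset L^q$ on bounded Lipschitz domains. By (6) and the Sobolev–Poincaré inequality, each body $B$ of $\mathcal L_U$ has a rigid motion $g_B$ with
$$\|u-g_B\|_{L^q(B)}\le C(t^{n-1}E)^{1/p}. \tag{8}$$

Let $z\in B$ be a marked point. Since $|B\cap B(z,rt)|\ge ct^n$, the mean of $|u-g_B|$ over this intersection is at most $Ct^{(n-1)/p-n/q}E^{1/p}$.

The mean of $|\nabla u|^p$ over $B(z,rt)$ is at most $C(1+E/t)$. By Poincaré's inequality, the mean of $|u-y(z)|$ over this ball is at most $Ct^{1-1/p}(1+E)^{1/p}$. By the scaled trace inequality, the same bound holds on the end disc of a cylinder ending at $z$.

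Comparing the two estimates on $B\cap B(z,rt)$ gives, for some $\gamma>0$,
$$|y(z)-g_B(z)|\le Ct^\gamma(1+E)^{1/p}. \tag{9}$$
Summing along a chain of bodies proves (a).

Suppose (b) fails for a sequence $t\to0$ and maps $u_t$ with $E\le M$. After composing with rigid motions, we may assume that $g_B=\mathrm{id}$ for one fixed body. By (9) and connectedness, all the $g_B$ are bounded. Along a subsequence they converge, and by (9) their limits form a realization.

Proposition 6(iv) supplies $j$ and $g$. Then (8) and (9) give the first two inequalities in (b) for small $t$.

If $c_j>0$, let $\nu$ be the direction of $\sigma_j$. Integrating along lines parallel to $\nu$, we see that the mean of $|\nabla u_t\,\nu|$ over $Z_j$ is at least the distance between the means of $u_t$ on the two end discs, divided by the length of $\sigma_j$. This ratio tends to $\lambda$. By (3),
$$\int_{Z_j}a_tW_0(\nabla u_t)\ge\frac{c_j}{W_*}\big(W_*-o(1)\big).$$
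So all the conclusions of (b) hold along the subsequence, a contradiction. ∎

## 6. Proof of Theorem 1

The next lemma is in the spirit of [8]. It explains why non-interpenetration places no restriction on $L^p$-limits.

**Lemma 9.** *Every $u\in L^p$ is an $L^p$-limit of endpoints of smooth paths of diffeomorphisms that start at the identity and have compact support in $\mathbb R^n\setminus\{0\}$.*

*Proof.* We may assume that $u$ is continuous on $\overline\Omega$. Fix an open ball $B$ containing $\overline\Omega$ and $u(\overline\Omega)$. Cover $\Omega$, up to a set of small measure, by finitely many disjoint closed balls $B_i\subset\Omega\setminus\{0\}$ on which $u$ is nearly constant. Choose distinct points $b_i\in B\setminus\{0\}$ near these values.

The manifold $B\setminus\{0\}$ is connected and has dimension at least two. So a compactly supported path of diffeomorphisms moves the centres of the $B_i$ to the $b_i$. Precompose it with a path that shrinks each $B_i$ sufficiently close to its centre. The endpoint is close to $u$ on the balls $B_i$. On the rest of $\Omega$ it differs from $u$ by at most $\operatorname{diam}B$. ∎

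**Proposition 10.** *Let $u_0=\mathrm{id},u_1,\dots,u_m\in L^p$. Let $c_0=0$, $c_1,\dots,c_m\ge0$ and $M,\varepsilon>0$. There is a two-phase coefficient $a$ such that:*

(i) *for each $j$ there is $\Phi_j\in\mathcal A$ with $\|\Phi_j-u_j\|_p\le\varepsilon$ and $E_a(\Phi_j)\le c_j+\varepsilon$;*

(ii) *if $E_a(u)\le M$, there are $j$ and a rigid motion $g$ with $\|u-g\circ u_j\|_p\le\varepsilon$ and $E_a(u)\ge c_j-\varepsilon$.*

*Proof.* Translate so that $0\in\Omega$. By Lemma 9, we may replace each $u_j$ by the endpoint $f_j$ of a path as in that lemma. Rescale so that $\overline\Omega$ and all the supports lie in $(-\frac12,\frac12)^n$. This multiplies energies and distances by fixed factors.

Extending the displacements periodically gives isotopies with $F_j=I$. We use the composite of Section 5 and choose its parameters in the following order.

*Choice of $\delta$.* By Proposition 6(i), $\nabla\Phi_j$ lies in a compact subset of $GL^+$ that is independent of $h$. Fix $\delta$ so that $\delta\|W_0(\nabla\Phi_j)\|_\infty\le\varepsilon/2$ for all $j$ and all small $h$.

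*Choice of $U$.* Since $a\ge\delta$, the bound $E_a(u)\le M$ gives $\|\nabla u\|_p\le C_\delta$. The gradient of any map $w=u-g\circ f_j$ satisfies a bound of the same form. Take $q>p$ as in Lemma 8. For $U'\Subset\Omega$, the Hölder and Sobolev inequalities give
$$\|w\|_{L^p(\Omega\setminus U')}\le C|\Omega\setminus U'|^{1/p-1/q}\big(\|w\|_{L^p(\Omega)}+C_\delta\big).$$
Fix $U'$ so large that, for all such $w$,
$$\|w\|_{L^p(\Omega)}\le2\|w\|_{L^p(U')}+\varepsilon/2. \tag{10}$$
Then fix a connected open set $U\Subset\Omega$ containing $\overline{U'}\cup\{0\}$.

*Choice of $h$ and $t$.* For a fixed large $C_1$ and small $h$, consider the balls $\widehat B_v=B(v,C_1h)$ with $v\in h\mathbb Z^n\cap U$. They lie in $\Omega$, cover $U'$, have bounded overlap, and satisfy $B_v\subset\widehat B_v$.

Apply Lemma 8(b) with $V=\Omega$ and tolerance $\min(h,\varepsilon)$. For $t$ small, depending on $h$, it gives $j$ and $g$ with $E_a(u)\ge c_j-\varepsilon$. It also shows that the mean of $u$ over $B_v$ is within $Ch$ of $g\circ f_j$ throughout $\widehat B_v$.

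Since $|B_v|\ge c|\widehat B_v|$, Poincaré's inequality yields
$$\int_{\widehat B_v}|u-g\circ f_j|^p\le Ch^p\int_{\widehat B_v}(1+|\nabla u|^p),$$
with $C$ independent of $h$ and $t$. Summing gives $\|u-g\circ f_j\|_{L^p(U')}\le Ch(1+C_\delta)$.

Choose $h$ so that this is at most $\varepsilon/4$ and $\|\Phi_j-f_j\|_p\le\varepsilon$ for all $j$. Then choose $t$ small. Now (10) gives (ii), and (7) gives (i). ∎

**Proof of Theorem 1.** Conditions 1–3 are necessary. Indeed, $\Gamma$-limits are lower semicontinuous, and every $E_a$ is nonnegative, invariant under rigid motions and zero at the identity.

Conversely, assume 1–3. By separability, there are $u_0=\mathrm{id},u_1,u_2,\dots$ such that the pairs $(u_j,\mathcal F(u_j))$ form a dense subset of $\{(u,\mathcal F(u)):\mathcal F(u)<\infty\}$. Let $a_k$ be given by Proposition 10 for $u_0,\dots,u_k$, with
$$c_j=\mathcal F(u_j),\qquad M=k,\qquad\varepsilon=1/k.$$

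By part (i), the $\Gamma$-upper limit of $E_{a_k}$ is at most $\mathcal F$ at every $u_j$. The $\Gamma$-upper limit is lower semicontinuous, so it is at most $\mathcal F$ everywhere.

Now let $w_k\to u$, with $E_{a_k}(w_k)$ bounded along a subsequence. For large $k$ in this subsequence, part (ii) gives $\tilde w_k=g_k\circ u_{j_k}$ with
$$\|w_k-\tilde w_k\|_p\le1/k,\qquad\mathcal F(\tilde w_k)\le E_{a_k}(w_k)+1/k.$$
Thus $\tilde w_k\to u$, and lower semicontinuity gives the liminf inequality.

If $w_k$ converges only weakly, so does $\tilde w_k$. This proves the statement about Mosco convergence. ∎

## 7. Proof of Theorem 2

We first prove (b) for $W\in\mathcal Q$. Recall that a finite quasiconvex function is continuous. Fix a compact set $\mathcal K\subset GL^+$ and $\varepsilon>0$.

**The composite.** Cover $\mathcal K$ by finitely many cubes of a fine rational grid in $\mathbb R^{n\times n}$, each meeting $\mathcal K$. Choose the grid so fine that, whenever $F\in\mathcal K$ and $G$ is a corner of a cube containing $F$,
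$$|F^{-1}|\,|G-F|\le\tfrac12,\qquad W(G)\le W(F)+\varepsilon. \tag{11}$$
List all the corners as $F_1,\dots,F_m$. Put $F_0=I$ and $c_j=W(F_j)$.

Join $I$ to $F_j$ by a smooth path $F^s$ in $GL^+$. Cut off the linear vector field that generates $(F^s)^{-1}$, so that it is unchanged near $0$ and supported in $B(0,\frac14)$. Extend it periodically, and let $\chi^s$ be its flow. Then $f_j^s=F^s\chi^s$ is an isotopy.

Take $U=(-\frac12,\frac32)^n$ and $V=(-1,2)^n$. Fix a small $h$ and form the coefficient $a=a_t$ of Section 5. Fix $\delta$ so that, by (7), each $\Phi_j$ has energy at most $c_j+\varepsilon$ per cell for all small $t$.

**Upper bound.** Write $F_j^{-1}\Phi_j$ as a composition of periodic elementary maps $\mathrm{id}+\psi_i$. For a box $Q$, put
$$\chi_Q=\min\big(1,\operatorname{dist}(\cdot,\mathbb R^n\setminus Q)/d\big),\qquad d=1+4\max_i\|\psi_i\|_\infty.$$
Each $\chi_Q\psi_i$ is $\frac34$-Lipschitz. So the composition $H_{Q,j}$ of the maps $\mathrm{id}+\chi_Q\psi_i$ is an orientation-preserving bi-Lipschitz homeomorphism, with constants independent of $Q$. It is the identity outside $Q$. Inside $Q$ it equals $F_j^{-1}\Phi_j$, except in a boundary layer of bounded width.

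Let $F\in\mathcal K$ and $k\in\mathbb N$. For each entry $F_{il}$, choose a continuous piecewise affine $\zeta_{il}:\mathbb R\to\mathbb R$ as follows. Its derivative is $k$-periodic, has mean $F_{il}$, and takes the two adjacent grid values on two intervals per period. Put
$$w_i(x)=\sum_l\zeta_{il}(x_l).$$
Then $w-Fx$ is $k\mathbb Z^n$-periodic, and $F^{-1}w$ is elementary by (11). The cube $(0,k)^n$ splits into a bounded number of boxes $Q$. On each of them, $\nabla w$ is a corner $F_j$ of the grid cube containing $F$.

Set $u=w\circ H_{Q,j}$ on each such box, and extend $u-Fx$ with period $k$. This is an orientation-preserving homeomorphism, with bi-Lipschitz constant independent of $k$. Outside a set of volume $O(k^{n-1})$ in $(0,k)^n$, its gradient agrees with the appropriate $\nabla\Phi_j$. Letting $k\to\infty$ with $t$ fixed gives
$$W_a(F)\le W(F)+2\varepsilon. \tag{12}$$

**A truncation inequality.** Put $\varrho=1+\max_j|F_j|$. There is a constant $C$ such that, for all $F\in\mathcal K$ and all Lipschitz maps $Y$ with $Y-Fx$ being $k\mathbb Z^n$-periodic,
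$$W(F)\le k^{-n}\int_{(0,k)^n}\Big(W(\nabla Y)\mathbf 1_{\{|\nabla Y|\le\varrho\}}+C|\nabla Y|\mathbf 1_{\{|\nabla Y|>\varrho\}}\Big). \tag{13}$$

To prove this, we apply Lipschitz truncation [2, 21] to $\psi=Y-Fx$. It gives a $k\mathbb Z^n$-periodic map $\tilde\psi$ with $|\nabla\tilde\psi|\le C_n\varrho$ and, in one period,
$$|\{\tilde\psi\ne\psi\}|\le\frac{C_n}{\varrho}\int_{\{|\nabla\psi|>2\varrho\}}|\nabla\psi|.$$
The map $\tilde\psi$ is the McShane extension of $\psi$ from the set where the maximal function of $|\nabla\psi|$ is at most $4\varrho$. This is why periodicity is preserved.

Where $|\nabla\psi|>2\varrho$, we have $|\nabla Y|>\varrho$ and $|\nabla\psi|\le2|\nabla Y|$. By quasiconvexity, $W(F)$ is at most the mean of $W(F+\nabla\tilde\psi)$. This integrand is uniformly bounded, and it equals $W(\nabla Y)$ almost everywhere on $\{\tilde\psi=\psi\}$. This proves (13).

**Lower bound.** Let $u=Fx+\varphi$ be a competitor in the cell formula, with mean energy $\bar E$. We may assume $\bar E\le\max_{\mathcal K}W$. For $z\in\mathbb Z^n$, let $E_z$ be the energy of $u$ in $z+V$. The mean of $E_z$ over $z$ modulo $k$ is $3^n\bar E$.

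Let $Y$ be the piecewise affine interpolant of $z\mapsto y(x_z)$ on the unit Kuhn triangulation. Then $Y-Fx$ is $k\mathbb Z^n$-periodic. Fix $M\ge1$, and apply Lemma 8 to $u(z+\cdot)$ for each $z$.

*Cells with $E_z\le M$.* We have $\Phi_j(x_{z'})=\Phi_j(x_0)+F_jz'$ for $z'\in\mathbb Z^n$. So for small $t$, Lemma 8(b) shows that $\nabla Y$ is as close as we wish to some $RF_j$, $R\in SO(n)$, throughout $z+(0,1)^n$. In particular,
$$|\nabla Y|\le\varrho,\qquad W(\nabla Y)\le c_j+\varepsilon\le\int_{z+Z_j}aW_0(\nabla u)+2\varepsilon$$
on this cell. The cylinders used for different cells are disjoint.

*Cells with $E_z>M$.* Here Lemma 8(a) gives
$$1+|\nabla Y|\le C(1+E_z)^{1/p}\le CM^{1/p-1}E_z.$$

Inserting both estimates in (13), we obtain
$$W(F)\le\bar E+2\varepsilon+CM^{1/p-1}\max_{\mathcal K}W,$$
with $C$ independent of $M,t,k,F$ and $u$. Choose $M$ large and then $t$ small. This gives $W_a\ge W-3\varepsilon$ on $\mathcal K$.

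Together with (12) and an exhaustion of $GL^+$, this proves (b) for $W\in\mathcal Q$. The upper bound used only homeomorphisms, and the lower bound holds for all competitors. So injectivity may be imposed.

**Polyconvex densities.** Let $W$ be polyconvex as in (b). Write $W=\sup_il_i$, where each $l_i$, $i\in\mathbb N$, is an affine function of the minors. The functions
$$W^{(k)}(F)=\max\Big(0,\ \max_{i\le k}\ \max_{R\in SO(n)}l_i(RF)\Big)$$
belong to $\mathcal Q$ and increase to $W$. By Dini's theorem they converge locally uniformly on $GL^+$. This completes (b).

**Proof of (a).** Each $W_a$ belongs to $\mathcal Q$, and $\mathcal Q$ is closed under locally uniform convergence.

Conversely, let $W\in\mathcal Q$, and let $\mathcal K\subset\mathbb R^{n\times n}$ be any compact set. Choose the grid to satisfy only the second condition in (11). Obtain $f_j$ from $F_jx$ by a smooth periodic modification that makes it the identity near $0$, and use Remark 7.

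In the upper bound, take $u=w+\chi_Q(\Phi_j-F_jx)$ on each box, with $d=1$. These maps are uniformly Lipschitz, and $W_0$ is locally bounded, so (12) follows as before. The lower bound is unchanged. ∎
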